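\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{Theoremx}{Theorem}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\newtheorem{Question}[Theorem]{Question}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\X}{\mathfrak X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\mm}{\mathfrak m}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Fil}{Fil}
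\DeclareMathOperator{\Hdg}{Hdg}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\spe}{sp}
\newcommand{\sExt}{\mathcal{E}xt}
\newcommand{\sHom}{\mathcal{H}om}

\title[Variational Hodge conjectures and formal schemes]{$p$-adic variational Hodge conjectures and formal schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the $p$-adic variational Hodge conjecture of Fontaine and Messing for smooth and proper formal schemes with projective special fibre. In this generality it is known for divisors, and its deformation part is known in every codimension.

We show that it fails over $\ZZ_p$ for every prime $p$, every dimension $d$, and every codimension $r$ with $2\leq r\leq d-1$. For formal abelian schemes, it fails precisely in the range $2\leq r\leq d-2$. Thus, classes in continuous $K$-theory need not algebraise, even modulo numerical equivalence. Finally, we prove that smooth and proper rigid analytic surfaces have the resolution property, and that almost all formal lifts of an abelian variety of dimension at least three have generic fibres without this property.
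\end{abstract}

\maketitle

\section{Introduction}

Let $\kappa$ be a perfect field of characteristic $p>0$. A \emph{formal variety} over $W(\kappa)$ is a smooth and proper formal scheme $\X$ whose special fibre $X_0$ is projective and geometrically connected. The rational crystalline cohomology $H^*(X_0)$ is identified with the de~Rham cohomology of $\X$, from which it inherits a Hodge filtration. Inside $H^{2r}(X_0)$, let $A^r(X_0)$ be the $\QQ$-span of the classes of algebraic cycles on $X_0$, and let $Z^r(\X)$ be the $\QQ$-span of the Chern characters $\ch_r$ of coherent sheaves on $\X$. There is an inclusion of $\QQ$-vector spaces
\begin{equation*}\tag{$\star$}\label{star}
 Z^r(\X)\,\subseteq\,\Hdg^r(\X)\,:=\,A^r(X_0)\cap\Fil^rH^{2r}(X_0).
\end{equation*}
The left hand side records which cycle classes come from characteristic zero. The right hand side can be computed by linear algebra.

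\subsection{The conjecture of Fontaine and Messing}
The $p$-adic variational Hodge conjecture reads as follows, see \cite[Conjecture 1.2]{BEK} and \cite[Conjecture 1.3]{AMMN}.

\begin{Conjecture}[Fontaine--Messing]\label{conj}
If $\X$ is the completion of a smooth and projective scheme over $W(\kappa)$, then \eqref{star} is an equality.
\end{Conjecture}

For $r=1$, this is a theorem of Berthelot and Ogus \cite[Theorem 3.8]{BO}. Writing $X_n$ for the reduction of $\X$ modulo $p^{n+1}$, Bloch, Esnault, and Kerz \cite{BEK} proposed to treat the general case along the two maps
\begin{equation*}\tag{$\star\star$}\label{starstar}
 K_0(\X)_\QQ\,\longrightarrow\,\widehat K_0(\X):=\Big(\varprojlim_n K_0(X_n)\Big)\otimes\QQ\,\longrightarrow\,K_0(X_0)_\QQ .
\end{equation*}
Lifting along the second map is the \emph{deformation problem}. They solved it for large $p$, and Antieau, Mathew, Morrow, and Nikolaus \cite{AMMN} solved it in general, building on work of Beilinson: the Hodge filtration is the only obstruction.

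Lifting along the first map is the \emph{algebraisation problem}. This map is not surjective in general \cite[Appendix B]{BEK2}, but Conjecture \ref{conj} only needs surjectivity modulo homological equivalence. For abelian schemes, a more precise question is stated in \cite[\S1.1]{KST}: does its image contain the kernel of $\psi^{m^2}-[m]^*$, where $\psi$ denotes the Adams operations? In equal characteristic zero, a positive answer would imply the Hodge conjecture for abelian varieties \cite{BEK2}.

\subsection{The question for formal schemes}
Both sides of \eqref{star} and all terms of \eqref{starstar} are defined for every formal variety. Moreover, neither the theorem on divisors nor the solution of the deformation problem needs $\X$ to be algebraisable. Continuous $K$-theory is itself a theory of formal schemes and rigid analytic spaces \cite{KST}. One is thus led to ask whether the algebraisation problem can be solved within formal geometry.

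\begin{Question}\label{question}
For which $d$ and $r$ is \eqref{star} an equality for all formal varieties of dimension $d$?
\end{Question}

Projective reduction has been proposed as the $p$-adic substitute for the K\"ahler condition \cite{HL, Li}. From this point of view, Question \ref{question} is a non-archimedean Hodge conjecture for K\"ahler manifolds. Over the complex numbers, Voisin \cite{Voisin} showed that Chern classes of coherent sheaves do not span the Hodge classes on a very general four-dimensional torus of Weil type. Her proof rests on the Hermite--Einstein metrics of Bando and Siu, which are not available here.

Two other variants of Conjecture \ref{conj} are known to fail. One cannot replace $\QQ$-classes by $\QQ_p$-classes, even for divisors: see Gregory and Liedtke \cite{GL}, as well as Lazda and P\'al \cite{LP} in equal characteristic. Neither of these works bears on Question \ref{question}, which concerns $\QQ$-classes and, as far as we know, has been open for all $2\leq r\leq d-1$.

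\subsection{Counter-examples}
Our main result answers Question \ref{question} completely. Its first assertion is standard.

\begin{Theoremx}[Proposition \ref{prop: simple} and Corollary \ref{cor: all}]
Let $p$ be a prime and let $0\leq r\leq d$.
\begin{enumerate}
\item If $r\leq 1$ or $r=d$, then \eqref{star} is an equality for every formal variety of dimension $d$.
\item If $2\leq r\leq d-1$, then there exist a formal variety $\X$ of dimension $d$ over $\ZZ_p$ and a class in $\Hdg^r(\X)$ that is not numerically equivalent to any class in $Z^r(\X)$. This persists after every finite extension of $\ZZ_p$.
\item For formal abelian schemes, \eqref{star} is always an equality if $r\leq1$ or $r\geq d-1$, and examples as in {\rm(2)} exist if $2\leq r\leq d-2$.
\end{enumerate}
\end{Theoremx}

The basic example for (2) is an explicit threefold whose special fibre is a product of three curves (Theorem \ref{thm: threefold}). The basic example for (3) is a $p$-adic counterpart of Voisin's torus.

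\begin{Theoremx}[Theorem \ref{thm: weil} and Corollary \ref{cor: kst}]
For every prime $p$, there exists a formal abelian scheme $\cA$ of dimension four over $\ZZ_p$ with the following properties.
\begin{enumerate}
\item $\Hdg^2(\cA)\neq0$, but $Z^1(\cA)=Z^2(\cA)=Z^3(\cA)=0$.
\item For every $m\geq2$, the kernel of $\psi^{m^2}-[m]^*$ on $\widehat K_0(\cA)$ is not contained in the image of $K_0(\cA)_\QQ$.
\item The special fibre, the $p$-divisible group, and all Tate modules of $\cA$ are isomorphic to those of a product of four elliptic curves over $\ZZ_p$.
\end{enumerate}
\end{Theoremx}

These examples are not algebraisable, and Conjecture \ref{conj} itself is left open. They show that a proof of it has to use algebraisability in an essential way. It is not enough that $\X$ is smooth and proper and that every $X_n$ is projective. Formal abelian schemes were used in a similar spirit by Petrov \cite{Petrov} to disprove Hodge symmetry for rigid varieties with projective reduction.

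\subsection{Vector bundles on rigid analytic varieties}
A space has the \emph{resolution property} if every coherent sheaf on it is a quotient of a vector bundle. Compact complex surfaces have this property by Schuster \cite{Schuster}, and very general complex tori of dimension at least three do not, by Voisin \cite[Appendix]{Voisin}. We obtain the same dichotomy over $p$-adic fields.

\begin{Theoremx}[Theorems \ref{thm: surfaces} and \ref{thm: resolution}]\leavevmode
\begin{enumerate}
\item Every smooth and proper rigid analytic surface over a $p$-adic field has the resolution property.
\item Let $A$ be an abelian variety of dimension at least three over a finite field $\kappa$. For almost all formal lifts of $A$ to $W(\kappa)$, every reflexive sheaf on the generic fibre is locally free, and the ideal sheaf of the origin is not a quotient of a vector bundle.
\end{enumerate}
\end{Theoremx}

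For abelian schemes, we follow Voisin's strategy of arranging that all sheaves have vanishing Chern numbers in degrees one and two. In place of metrics, we use Langton's semistable reduction \cite{Langton}, which Li \cite{Li} carried over to rigid geometry, and Langer's theorems in characteristic $p$ \cite{Langer1, Langer2}. The threefold needs a different and more elementary argument.

\subsection{Organisation}
Section \ref{sec: general} contains reduction steps and the cases in which \eqref{star} is an equality.

In Section \ref{sec: linear}, we describe formal lifts of abelian varieties by period matrices and compute their Hodge classes.

In Section \ref{sec: sheaves}, we determine the reflexive sheaves on formal abelian schemes with few Hodge classes.

In Section \ref{sec: surfaces}, we prove the resolution property for surfaces.

The counter-examples are constructed in Section \ref{sec: counter}.

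\section*{Notations and Conventions}
The following symbols keep their meaning throughout.
\[
\begin{array}{ll}
\kappa & \text{a perfect field of characteristic } p>0\\
k,\ W & \text{an algebraic closure of $\FF_p$ and its ring of Witt vectors}\\
R,\ \varpi & \text{a discrete valuation ring finite over $W(\kappa)$, and a uniformiser}\\
X_0,\ \X_\eta & \text{the special fibre and the rigid generic fibre of }\X\\
\varphi & \text{the Frobenius on crystalline cohomology}
\end{array}
\]
Formal varieties over $R$ are defined as over $W(\kappa)$, and their dimension is the relative one. We identify a projective $R$-scheme with its completion, and we identify coherent sheaves on the two by Grothendieck's existence theorem. Cup products are written by juxtaposition. A $p$-adic field is a finite extension of $\QQ_p$.

\section{Generalities}\label{sec: general}

In this section, we collect the formal properties of \eqref{star}. None of them is new.

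\subsection{Setup}
A formal variety $\X$ over $R$ is covered by open subsets $\Spf\Lambda$, where $\Lambda$ is a regular domain that is flat over $R$. Ranks, duals, and reflexivity of coherent sheaves refer to the corresponding $\Lambda$-modules. By regularity, every coherent sheaf is a perfect complex, and we let $K_0(\X)$ be the Grothendieck group of either category.

For a coherent sheaf $\cF$, put $\cF_0:=\cF/\varpi\cF$. Its derived restriction to $X_0$ has the class
\[
 \spe(\cF)\,:=\,[\cF_0]-[\cF[\varpi]]\,\in\,K_0(X_0),
\]
and we set $\ch_r(\cF):=\ch_r(\spe(\cF))$. The map $\spe$ is additive and preserves ranks. It commutes with derived pull-backs and with derived push-forwards along morphisms of formal varieties.

Moreover, $\spe$ vanishes on sheaves that are killed by a power of $\varpi$. Thus, when computing $\ch_r(\cF)$, we may assume that $\cF$ is flat over $R$. Since every coherent sheaf on $\X_\eta$ has a model on $\X$, it also follows that $Z^r(\X)$ depends only on the coherent sheaves on $\X_\eta$, see \cite[\S4]{Li}.

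\subsection{Field extensions}

\begin{Lemma}\label{lem: extension}
Let $\X$ be a formal variety over $W(\kappa)$ and let $R/W(\kappa)$ be totally ramified. Then $Z^r(\X_R)=Z^r(\X)$.
\end{Lemma}

\begin{proof}
Pulling back to $\X_R$ does not change $\spe$. Conversely, let $\cF$ be an $R$-flat sheaf on $\X_R$ and view it as a sheaf on $\X$. Then $\cF/p\cF$ is an iterated extension of $[R:W(\kappa)]$ copies of $\cF/\varpi\cF$.
\end{proof}

\begin{Definition}
Let $\X$ be a formal variety over $\ZZ_p$. A class in $\Hdg^r(\X)$ is \emph{non-algebraisable} if, over $k$, it is not numerically equivalent to any class in $Z^r(\X_W)$.
\end{Definition}

Every finite extension $R$ of $\ZZ_p$ embeds into a finite extension of $W$. By Lemma \ref{lem: extension}, a non-algebraisable class is therefore not numerically equivalent to any class in $Z^r(\X_R)$.

\subsection{Hodge classes and deformations}
Since we rely on the inclusion \eqref{star} for non-algebraisable $\X$, we recall its proof.

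\begin{Proposition}\label{prop: necessary}
If $\X$ is a formal variety over $W(\kappa)$, then $Z^r(\X)\subseteq\Hdg^r(\X)$.
\end{Proposition}

\begin{proof}
The obstruction to lifting a line bundle from $X_n$ to $X_{n+1}$ is killed by $p$. Hence a power of an ample line bundle on $X_0$ lifts to $X_n$, which is thus projective.

Let $\cF$ be flat over $W(\kappa)$. Its restriction to $X_n$ has a finite resolution by vector bundles. Under the comparison isomorphism modulo $p^{n+1}$, the de~Rham Chern classes of a vector bundle on $X_n$ are the crystalline Chern classes of its restriction to $X_0$ \cite{BI}. The $i$-th of them comes from the cohomology of $\Omega^{\geq i}_{X_n}$. Since $r!\,\ch_r$ is an integral polynomial in the Chern classes, $r!\,\ch_r(\cF)$ maps to zero in $H^{2r}(X_n,\Omega^{<r}_{X_n})$ for all $n$. These modules have finite length and their inverse limit is $H^{2r}(\X,\Omega_\X^{<r})$, which proves the claim.
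\end{proof}

The next result is \cite[Theorem D]{AMMN} together with the fibre square from which it is deduced. Both are established for formal schemes in \cite[\S4]{AMMN}. We state them for $\widehat K_0(\X)$, which is a quotient of the continuous $K_0$-group used there. They are needed only for Corollary \ref{cor: kst}.

\begin{Theorem}[Antieau--Mathew--Morrow--Nikolaus]\label{thm: ammn}
Let $\X$ be a formal variety over $W(\kappa)$.
\begin{enumerate}
\item A class $x\in K_0(X_0)_\QQ$ with $\ch_r(x)\in\Fil^r$ for all $r$ lifts to $\widehat K_0(\X)$.
\item The kernel of $\widehat K_0(\X)\to K_0(X_0)_\QQ$ is, functorially in $\X$, a quotient of $\bigoplus_i H^{2i-1}(\X,\Omega_\X^{<i})\otimes\QQ$.
\end{enumerate}
\end{Theorem}

\subsection{Some simple cases}

\begin{Proposition}\label{prop: simple}
Let $\X$ be a formal variety of dimension $d$ over $W(\kappa)$. Then \eqref{star} is an equality for $r\in\{0,1,d\}$. If $\X$ is a formal abelian scheme, then it is also an equality for $r=d-1$.
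\end{Proposition}

\begin{proof}
The case $r=0$ is clear. For $r=1$, a line bundle on $X_0$ whose first Chern class lies in $\Fil^1$ has a power that lifts to $\X$ by \cite[Theorem 3.8]{BO}. For $r=d$, the space $A^d(X_0)$ is spanned by the class of a closed point, which lifts by smoothness.

Let $\X$ be a formal abelian scheme with dual $\X^\vee$. The cohomological Fourier transform $H^{2i}(X_0)\to H^{2d-2i}(X_0^\vee)$ is an isomorphism, and its inverse is the Fourier transform of $X_0^\vee$ up to sign. The Poincar\'e bundle is defined on $\X\times\X^\vee$, so its first Chern class lies in $\Fil^1$ and the transform maps $\Hdg^i$ to $\Hdg^{d-i}$. By Grothendieck--Riemann--Roch, it maps $Z^i$ to $Z^{d-i}$. Thus, the case $r=d-1$ for $\X$ follows from the case $r=1$ for $\X^\vee$.
\end{proof}

\begin{Lemma}\label{lem: products}
Let $z\in\Hdg^r(\X)$ be non-algebraisable, let $\cE$ be an elliptic curve over $\ZZ_p$, and let $a,b\geq0$. Then $\Hdg^{r+a}(\X\times\cE^a\times\cE^b)$ contains a non-algebraisable class.
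\end{Lemma}

\begin{proof}
Consider the exterior product of $z$, the class of the origin of $\cE^a$, and the fundamental class of $\cE^b$. Restriction to $\X\times\cE^a\times\{0\}$ followed by push-forward to $\X$ sends it to $z$. This operation respects numerical equivalence, and it maps $Z^{r+a}$ to $Z^r$ by Grothendieck--Riemann--Roch.
\end{proof}

\section{A translation into linear algebra}\label{sec: linear}

In this section, we compute the right hand side of \eqref{star} for formal abelian schemes.

\subsection{Formal lifts}
Let $A$ be an abelian variety of dimension $g$ over a finite field $\kappa$ and put $D:=H^1_{\rm cris}(A/W(\kappa))$. Choose a formal lift $\cA^\circ$ of $A$ to $W(\kappa)$ and a decomposition $D=U\oplus V$, where $V$ is the Hodge filtration of $\cA^\circ$. The divided powers on $(p^2)$ are topologically nilpotent, also for $p=2$. Hence Grothendieck--Messing theory \cite[Chapter V]{Messing} gives the following.
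\begin{enumerate}
\item The formal lifts of $\cA^\circ$ modulo $p^2$ are in bijection with the elements $N\in p^2\Hom(V,U)$. The lift $\cA_N$ has Hodge filtration $(1+N)V$.
\item A homomorphism modulo $p^2$ between formal abelian schemes, or between their $p$-divisible groups, lifts if and only if it respects the Hodge filtrations.
\end{enumerate}
The formal lifts of $A$ thus form finitely many copies of a compact group, and \emph{almost all} refers to its Haar measure.

We extend $N$ by zero on $U$, and then to a derivation of $H^*(A)=\bigwedge^*D\otimes\QQ$. The Hodge filtration of $\cA_N$ is
\begin{equation}\label{eq: filtration}
 \Fil^rH^*(A)\,=\,\exp(N)\Big(\bigoplus_{b\geq r}{\bigwedge}^*U\otimes{\bigwedge}^bV\otimes\QQ\Big).
\end{equation}

\begin{Proposition}\label{prop: generic}
Almost all formal lifts $\cA$ of $A$ satisfy $\Hdg^r(\cA_W)=0$ for $0<r<g$.
\end{Proposition}

\begin{proof}
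Since $k$ is countable, so is $A^r(A_k)$. It therefore suffices to show that a non-zero class $z\in H^{2r}(A_k)$ lies in $\Fil^r$ only for $N$ in a set of measure zero. By \eqref{eq: filtration}, this condition is polynomial in $N$, and we have to see that it does not hold identically.

Put $D':=D\otimes W[1/p]$. Every $g$-dimensional subspace $P\subset D'$ defines a filtration $\Fil_P^\bullet$ on $\bigwedge^{2r}D'$. The subspaces $(1+N)V$ are Zariski dense in the Grassmannian. If the condition held identically, then $z$ would lie in $\bigcap_P\Fil^r_P$. This intersection is stable under $\GL(D')$. It is a proper subspace, because $\bigwedge^{r+1}U\otimes\bigwedge^{r-1}V\neq0$. As $\bigwedge^{2r}D'$ is irreducible, we would get $z=0$.
\end{proof}

\subsection{Powers of an ordinary elliptic curve}\label{subsec: powers}
Fix an ordinary elliptic curve $E$ over $\FF_p$ and let $\cE$ be its canonical lift to $\ZZ_p$. The eigenvalues of Frobenius are a unit $u\in\ZZ_p$ and $\bar u=p/u$. They generate an imaginary quadratic field $F\subset\QQ_p$. We choose a basis $e,f$ of $H^1_{\rm cris}(E/\ZZ_p)$ such that
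\[
 \varphi(e)=ue,\qquad\varphi(f)=\bar uf,\qquad ef=[0].
\]
The Hodge filtration of $\cE$ is spanned by $f$.

Let $A=E^g$ and $\cA^\circ=\cE^g$. Denote by $e_i,f_i$ the pull-backs of $e,f$ from the $i$-th factor, and let $U$ and $V$ be spanned by the $e_i$ and the $f_i$, respectively. We write
\[
 N(f_j)\,=\,\sum_i t_{ij}e_i ,
\]
call $T=(t_{ij})\in p^2\,{\rm Mat}_{g\times g}(\ZZ_p)$ the \emph{period matrix}, and put $\cA_T:=\cA_N$. For subsets $I,J\subseteq\{1,\dots,g\}$, we have the monomials $e_If_J$, which form a basis of $H^*(A)$.

An endomorphism $a\in\ZZ[u]$ of $E$ acts on $e$ by $a$ and on $f$ by $\bar a$. For $i\neq j$, the homomorphism $x\mapsto x_i+ax_j$ pulls $[0]$ back to $(e_i+ae_j)(f_i+\bar af_j)$. Taking $a=1$ and $a=u$, we find that
\begin{equation}\label{eq: divisors}
 D_{ij}:=e_if_j+e_jf_i\qquad\text{and}\qquad D'_{ij}:=(u-\bar u)(e_if_j-e_jf_i)
\end{equation}
are integral combinations of classes of symmetric divisors. In particular, every $e_if_j$ is an $F$-linear combination of divisor classes.

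\begin{Lemma}\label{lem: algebraic}
Let $z\in A^r(A_k)$.
\begin{enumerate}
\item The class $z$ is an $F$-linear combination of monomials $e_If_J$ with $|I|=|J|=r$. If $z$ is numerically trivial, then $z=0$.
\item The class $z$ lies in $\Hdg^r(\cA_{T,W})$ if and only if $Nz=0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We have $\varphi(z)=p^rz$, and $e_If_J$ has slope $|J|$. So only monomials with $|I|=|J|=r$ occur in $z$. Up to sign, the coefficient of $e_If_J$ is the intersection number of $z$ with the complementary monomial. The latter is a product of classes $e_if_j$, and hence an $F$-linear combination of algebraic classes. This proves (1).

The class $N^jz$ has degree $r-j$ in the $f_i$. Applying \eqref{eq: filtration} to $\exp(-N)z=z-Nz+\cdots$ gives (2).
\end{proof}

\subsection{Weil classes}
Now let $g=4$. We call $\{1,2\}$ and $\{3,4\}$ the two \emph{blocks}, and we set
\[
 w_+:=e_1f_3e_2f_4,\qquad w_-:=e_3f_1e_4f_2,\qquad w:=w_++w_-.
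\]
With the notation of \eqref{eq: divisors}, we have
\begin{equation}\label{eq: weil}
 2w\,=\,D_{13}D_{24}+(u-\bar u)^{-2}D'_{13}D'_{24}.
\end{equation}
Since $(u-\bar u)^2\in\ZZ$, the class $w$ lies in $A^2(E^4)$. Its self-intersection number is $\pm2$.

\begin{Proposition}\label{prop: weil}
Assume that $t_{ij}=0$ whenever $i$ and $j$ lie in the same block, and that the remaining eight entries of $T$ are linearly independent over $F$. Then $w\in\Hdg^2(\cA_T)$, and
\[
 \Hdg^1(\cA_{T,W})=\Hdg^3(\cA_{T,W})=0,\qquad\Hdg^2(\cA_{T,W})\subseteq Fw_++Fw_-.
\]
\end{Proposition}

\begin{proof}
Let $N_{ij}$ be the derivation that sends $f_j$ to $e_i$ and kills the other basis vectors. Then $N=\sum t_{ij}N_{ij}$, where $i$ and $j$ run over different blocks. Each of these $N_{ij}$ kills $w_+$ and $w_-$, so $w$ is a Hodge class.

Let $z\in\Hdg^r(\cA_{T,W})$. By Lemma \ref{lem: algebraic} and the independence of the $t_{ij}$, we have $N_{ij}z=0$ for all eight pairs. The operator $N_{ij}$ sends the monomials $e_If_J$ with $j\in J$ and $i\notin I$ to distinct monomials, up to sign, and it kills the others. Hence every monomial $e_If_J$ occurring in $z$ has the following property: if $J$ meets one block, then $I$ contains the other. Since $|I|=|J|=r$, this is impossible for $r=1$ and for $r=3$. For $r=2$, it leaves only $w_+$ and $w_-$.
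\end{proof}

The space $\Hdg^r$ is sensitive to the $F$-linear relations among the $t_{ij}$, whereas the Galois representations are not. The change of basis over $\ZZ_p$ in the next proof is the one used for multiplicative period matrices in \cite[\S6]{GL}.

\begin{Proposition}\label{prop: tate modules}
For every period matrix $T$, there is a product of elliptic curves over $\ZZ_p$ with the same special fibre, $p$-divisible group, and Tate modules as $\cA_T$.
\end{Proposition}

\begin{proof}
Choose $P,Q\in\GL_g(\ZZ_p)$ such that $T':=PTQ^{-1}$ is diagonal. Then $\cA_{T'}$ is a product of elliptic curves. The group $\cE[p^\infty]$ is the direct sum of its \'etale and its multiplicative part. So $\cE^g[p^\infty]$ has an automorphism that acts by $P$ on $U$ and by $Q$ on $V$. It carries the Hodge filtration of $\cA_T$ to that of $\cA_{T'}$. Its reduction modulo $p^2$ therefore lifts to an isomorphism between the $p$-divisible groups of $\cA_T$ and $\cA_{T'}$. For $\ell\neq p$, the $\ell$-adic Tate modules depend only on the special fibre.
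\end{proof}

\section{Sheaves on formal abelian schemes}\label{sec: sheaves}

In this section, $R$ is a finite extension of $W$ and $\cA$ is a formal abelian scheme of dimension $g\geq3$ over $R$. We fix an ample class $h$ on its special fibre $A$. Degrees, slopes, and semistability on $A$ are taken with respect to $h$. Our aim is the following result.

\begin{Theorem}\label{thm: sheaves}
Assume that every coherent sheaf $\cF$ on $\cA$ satisfies
\begin{equation}\label{eq: hypothesis}
 \ch_1(\cF)\,h^{g-1}\,=\,\ch_2(\cF)\,h^{g-2}\,=\,0.
\end{equation}
\begin{enumerate}
\item Every reflexive sheaf on $\cA$ contains a vector bundle with the same generic fibre. The Chern classes of its special fibre are numerically trivial in all positive degrees.
\item For every coherent sheaf $\cF$ on $\cA$, the classes $\ch_1(\cF)$ and $\ch_2(\cF)$ are numerically trivial.
\end{enumerate}
\end{Theorem}

\subsection{Semistable reduction}
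The first step is a case of Langton's theorem, see \cite{Langton} and \cite[\S5]{Li}. We include the argument in the form that we need.

\begin{Lemma}\label{lem: langton}
Assume that every coherent sheaf on $\cA$ has degree zero. Then every non-zero reflexive sheaf $\cF$ on $\cA$ contains a reflexive sheaf $\cF'$ with the same generic fibre such that $\cF'_0$ is torsion free and semistable.
\end{Lemma}

\begin{proof}
A reflexive sheaf is the dual of some $\cG$, so its special fibre embeds into $\sHom(\cG,\OO_A)$ and is torsion free. Put $\cF^0:=\cF$. Suppose that the reflexive sheaf $\cF^n$ has been constructed and that $\cF^n_0$ is not semistable. Let $B^n\subset\cF^n_0$ be the maximal destabilising subsheaf, and set
\[
 G^n:=\cF_0^n/B^n,\qquad\cF^{n+1}:=\ker(\cF^n\to G^n).
\]
Locally, $(\varpi)$ is the only associated prime of $G^n$. Hence $\cF^{n+1}$ is reflexive, and it has the same generic fibre as $\cF$. We have to show that this process stops, so assume that it does not.

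There are exact sequences
\[
 0\to G^n\to\cF_0^{n+1}\to B^n\to0,
\]
in which the first map is induced by $\varpi$. They give maps $\beta_n:B^{n+1}\to B^n$ and $\gamma_n:G^n\to G^{n+1}$. Both have the kernel $B^{n+1}\cap G^n$ and the cokernel $\cF_0^{n+1}/(B^{n+1}+G^n)$.

Since $\mu_{\max}(G^n)<\mu(B^n)$, we have $\mu(B^{n+1})\leq\mu(B^n)$, and equality forces $\beta_n$ to be injective. These slopes are positive and have bounded denominators. So for large $n$, first the slope and then the rank of $B^n$ become constant. From then on, $\beta_n$ and $\gamma_n$ are injective, and they are bijective in codimension one. The $G^n$ then form an increasing chain inside their common double dual, and this chain stabilises. After renumbering, every $\gamma_n$ is an isomorphism.

This means that $\varpi^i:\cF^0/\cF^1\to\cF^i/\cF^{i+1}$ is bijective for all $i$. Consequently, $\cF^i=\varpi^i\cF^0+\cF^n$ for all $i\leq n$. The $\varpi$-adic filtration of $Q_n:=\cF^0/\cF^n$ therefore has $n$ graded pieces, which are identified with $G^0$ by the powers of $\varpi$. Thus, $Q_n$ is flat over $R/\varpi^n$ and $Q_{n+1}/\varpi^nQ_{n+1}=Q_n$. The limit of the $Q_n$ is an $R$-flat coherent sheaf on $\cA$ with special fibre $G^0$. Its degree is $-\deg B^0<0$, which contradicts our assumption.
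\end{proof}

\subsection{Local freeness}
The input from characteristic $p$ is the following.

\begin{Theorem}[Mehta--Ramanathan, Langer]\label{thm: langer}
Let $M$ be a semistable reflexive sheaf of degree zero on $A$. Then $\ch_2(M)\,h^{g-2}\leq0$. If equality holds, then $M$ is locally free with numerically trivial Chern classes.
\end{Theorem}

\begin{proof}
As $\Omega^1_A$ is trivial, $M$ is strongly semistable by \cite[Theorem 2.1]{MR}. Bogomolov's inequality for strongly semistable sheaves \cite[Theorem 3.2]{Langer1} and the Hodge index theorem give
\[
 2\,{\rm rk}(M)\,\ch_2(M)\,h^{g-2}\,\leq\,c_1(M)^2\,h^{g-2}\,\leq\,0.
\]
The last assertion is \cite[Theorem 4.1]{Langer2}.
\end{proof}

To return to characteristic zero, we use a standard fact from commutative algebra.

\begin{Lemma}\label{lem: local}
Let $(\Lambda,\mm)$ be a regular local ring of dimension $n\geq4$, let $\varpi\in\mm\setminus\mm^2$, and let $M$ be a reflexive $\Lambda$-module. Suppose that there is an exact sequence
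\[
 0\to M/\varpi M\to P\to C\to0,
\]
where $P$ is finite and free over $\Lambda/\varpi$ and $C$ has finite length. Then $C=0$.
\end{Lemma}

\begin{proof}
Since $P$ has depth at least three, we have $H^1_\mm(M/\varpi M)\cong C$ and $H^2_\mm(M/\varpi M)=0$. Since $M$ has depth at least two, we obtain an exact sequence
\[
 0\to C\to H^2_\mm(M)\xrightarrow{\ \varpi\ }H^2_\mm(M)\to0.
\]
At every non-maximal prime, the reflexive module $M$ has projective dimension at most $n-3$. So $\Ext^{n-2}_\Lambda(M,\Lambda)$ has finite length, and so does its Matlis dual $H^2_\mm(M)$. A surjective endomorphism of a module of finite length is injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: sheaves}]
(1) By Lemma \ref{lem: langton}, we may assume that our reflexive sheaf $\cF$ has a torsion free and semistable special fibre. Then $M:=\cF_0^{\vee\vee}$ is semistable of degree zero, and $C:=M/\cF_0$ is supported in codimension at least two. By \eqref{eq: hypothesis}, we have
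\[
 \ch_2(M)\,h^{g-2}\,=\,\ch_2(C)\,h^{g-2},
\]
and $\ch_2(C)$ is the effective cycle of codimension two associated to $C$. By Theorem \ref{thm: langer}, both sides vanish. Hence $M$ is locally free with numerically trivial Chern classes, and $C$ is supported in codimension at least three in $A$.

If $C$ were non-zero, then Lemma \ref{lem: local} at a generic point of its support would give a contradiction. So $\cF_0=M$ is locally free, and so is the $R$-flat sheaf $\cF$.

(2) First, let $\cF$ have rank zero. We may assume that it is $R$-flat. Then $\ch_1(\cF)$ is the effective divisor associated to $\cF_0$, which is zero by \eqref{eq: hypothesis}. Thus $\ch_2(\cF)$ is the effective cycle of codimension two associated to $\cF_0$, which is zero for the same reason.

In general, the kernel and the cokernel of $\cF\to\cF^{\vee\vee}$ have rank zero, and the claim for $\cF^{\vee\vee}$ follows from (1).
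\end{proof}

\section{Rigid analytic surfaces}\label{sec: surfaces}

In this section, we establish the resolution property in dimension two. We use Serre's construction of vector bundles by extensions, which also underlies the corresponding results for complex and for algebraic surfaces \cite{Schuster, SV, Gross}. No assumption on the reduction is needed.

\begin{Theorem}\label{thm: surfaces}
Let $X$ be a smooth and proper rigid analytic surface over a $p$-adic field. Then every coherent sheaf on $X$ is a quotient of a vector bundle.
\end{Theorem}

\begin{proof}
\emph{Step 1: torsion free sheaves.} Let $G$ be torsion free. Then $M:=G^{\vee\vee}$ is locally free and $Q_0:=M/G$ has finite support. Let $\Sigma$ be a finite set containing this support.

The space $H^0(X,M\otimes\omega_X)$ is finite-dimensional, and each of its non-zero elements is non-zero at infinitely many points. So we can choose disjoint finite sets $S_1,S_2\subset X\setminus\Sigma$ such that, for $Q_i:=M|_{S_i}$, the maps
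\[
 H^0(X,M\otimes\omega_X)\,\to\,H^0(X,Q_i\otimes\omega_X),\qquad i=1,2,
\]
are injective. By Serre duality \cite{Beyer}, the maps $\Ext^2(Q_i,\OO_X)\to\Ext^2(M,\OO_X)$ are surjective for $i=1,2$.

Let $G'\subseteq G$ be the kernel of $M\to Q_0\oplus Q_1\oplus Q_2$. We have an exact sequence
\[
 \Ext^1(G',\OO_X)\,\to\,\bigoplus_{i=0}^2\Ext^2(Q_i,\OO_X)\,\to\,\Ext^2(M,\OO_X).
\]
Its middle term is the space of sections of the finitely supported sheaf $\sExt^1(G',\OO_X)$. Two of the three summands surject onto the last term, so $\Ext^1(G',\OO_X)$ surjects onto each summand. The three supports being disjoint, $\Ext^1(G',\OO_X)$ generates $\sExt^1(G',\OO_X)$ at every point.

A finite set of generators defines an extension
\[
 0\to\OO_X^n\to P\to G'\to0
\]
with $\sExt^1(P,\OO_X)=0$. As $P$ is torsion free, it has local projective dimension at most one, and so it is locally free. The map $P\to G$ is surjective outside $S_1\cup S_2$. Repeating the construction with $\Sigma\cup S_1\cup S_2$ in place of $\Sigma$ and adding the two maps, we obtain a surjection from a vector bundle onto $G$.

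\emph{Step 2: the general case.} By Step 1, it suffices to write a coherent sheaf $H$ as a quotient of a torsion free sheaf. Let $H'\subseteq H$ be the torsion subsheaf and put $G:=H/H'$. After pulling back along a surjection from a vector bundle onto $G$, we may assume that $G$ is locally free.

Let $C\subset X$ be the closed subspace defined by the annihilator of $H'$. It has dimension at most one and admits a proper formal model \cite{Lutkebohmert}. The special fibre of this model is projective, and line bundles on it are unobstructed. So $C$ is projective by Grothendieck's algebraisation theorem.

Choose disjoint and linearly equivalent effective Cartier divisors $D_1,D_2$ on $C$ that are so ample that $H'(D_i)$ is globally generated and $H^1(C,G^\vee\otimes H'(D_i))=0$. The ideal $I_i\subseteq\OO_X$ of $D_i$ surjects onto $\OO_C(-D_i)$. Hence $H'$ is a quotient of a sum of copies of $I_1$.

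Next, the pull-back map
\[
 H^1(X,G^\vee\otimes H')=\Ext^1(G,H')\,\to\,\Ext^1(I_i\otimes G,H')
\]
factors through $H^1(X,\sHom(I_i\otimes G,H'))$. The map $G^\vee\otimes H'\to\sHom(I_i\otimes G,H')$ in turn factors through $G^\vee\otimes H'(D_i)$. So the pull-back map is zero, and $I_i\otimes G\to G$ lifts to $H$. Since $I_1+I_2=\OO_X$, we conclude that $H$ is a quotient of $I_1^{\oplus n}\oplus(I_1\otimes G)\oplus(I_2\otimes G)$ for some $n$.
\end{proof}

\section{Counter-examples}\label{sec: counter}

We now construct the examples announced in the introduction. We keep the notation of Section \ref{subsec: powers}.

\subsection{An abelian fourfold}
Since $\ZZ_p$ is uncountable, period matrices as in Proposition \ref{prop: weil} exist for every $p$.

\begin{Theorem}\label{thm: weil}
Let $T$ be as in Proposition \ref{prop: weil} and put $\cA:=\cA_T$. Then $Z^r(\cA_W)=0$ for $r=1,2,3$, and $w\in\Hdg^2(\cA)$ is non-algebraisable. Moreover, $\cA$ has the same special fibre, $p$-divisible group, and Tate modules as a product of elliptic curves over $\ZZ_p$.
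\end{Theorem}

\begin{proof}
The cases $r=1,3$ follow from Propositions \ref{prop: necessary} and \ref{prop: weil}. By the same two results, $Z^2(\cA_W)\subseteq Fw_++Fw_-$.

The class $h:=\sum_ie_if_i$ is ample. Each $e_if_i$ has a factor in common with $w_+$ and a factor in common with $w_-$, so $hw_+=hw_-=0$. Thus \eqref{eq: hypothesis} holds for $\cA_W$. By Theorem \ref{thm: sheaves}, all classes in $Z^2(\cA_W)$ are numerically trivial, and so they vanish by Lemma \ref{lem: algebraic}. On the other hand, $w^2\neq0$. The last assertion is Proposition \ref{prop: tate modules}.
\end{proof}

The question from \cite[\S1.1]{KST} therefore has a negative answer for formal abelian schemes.

\begin{Corollary}\label{cor: kst}
Let $\cA$ be as in Theorem \ref{thm: weil} and let $m\geq2$. Then there exists a class $\hat x\in\widehat K_0(\cA)$ with $\psi^{m^2}\hat x=[m]^*\hat x$ that does not come from $K_0(\cA)_\QQ$.
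\end{Corollary}

\begin{proof}
By \eqref{eq: weil}, the class $w$ is represented by a rational combination of products of two symmetric divisors. Let $x\in K_0(E^4)_\QQ$ correspond to this cycle under the Chern character. Then $\psi^{m^2}x=[m]^*x=m^4x$. By Theorem \ref{thm: ammn}.(1), $x$ lifts to $\widehat K_0(\cA)$.

By Theorem \ref{thm: ammn}.(2), the kernel of $\widehat K_0(\cA)\to K_0(E^4)_\QQ$ is killed by a product of operators $[m]^*-m^{2i-1}$. So $[m]^*-m^4$ is invertible on this kernel, and $x$ has a unique lift $\hat x$ with $[m]^*\hat x=m^4\hat x$. Since $m^{-4}\psi^{m^2}\hat x$ is another such lift, it is equal to $\hat x$. Finally, $\ch_2(x)=w$ does not lie in $Z^2(\cA)$.
\end{proof}

\subsection{Failure of the resolution property}

\begin{Theorem}\label{thm: resolution}
Let $A$ be an abelian variety of dimension $g\geq3$ over a finite field $\kappa$. For almost all formal lifts $\cA$ of $A$ to $W(\kappa)$, the following holds on $\cA_\eta$, and also after every finite extension of the ground field.
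\begin{enumerate}
\item Every reflexive sheaf is locally free, and its Chern character is numerically trivial in positive degrees.
\item The ideal sheaf of the origin is not a quotient of a vector bundle.
\item The class of the structure sheaf of the origin is not a $\QQ$-linear combination of classes of vector bundles.
\end{enumerate}
\end{Theorem}

\begin{proof}
Choose $\cA$ as in Proposition \ref{prop: generic}. Duals commute with flat base change and local freeness descends, so we may work over a finite extension $R$ of $W$. Since $g\geq3$, Lemma \ref{lem: extension} and Proposition \ref{prop: necessary} give $Z^1(\cA_R)=Z^2(\cA_R)=0$. Thus, Theorem \ref{thm: sheaves} applies.

The double dual of any model of a reflexive sheaf on the generic fibre is a reflexive model, and (1) follows.

Suppose that the ideal sheaf of the origin is the image of a map $P\to\OO$ from a vector bundle. The kernel of this map is reflexive, and hence locally free by (1). So the residue field of the origin has projective dimension at most two over a regular local ring of dimension $g\geq3$. This is impossible, which proves (2).

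Finally, $\ch_g$ of the structure sheaf of the origin is the class of a point, so (3) follows from (1).
\end{proof}

\subsection{A threefold}
By Proposition \ref{prop: simple}, a counter-example for curve classes cannot be a formal abelian scheme. We will find one inside a formal abelian fourfold.

Put $t:=p^2$ and let $\cA$ be the lift of $E^4$ whose period matrix has the single non-zero entry $t_{24}=t$. Its Hodge filtration is spanned by
\[
 f_1,\quad f_2,\quad f_3,\quad f_4+te_2.
\]
The projection onto the first three factors respects the Hodge filtrations. It therefore lifts to a homomorphism $\cA\to\cE^3$, which is smooth because its special fibre is.

By Poonen's Bertini theorem \cite{Poonen}, there exists a smooth ample curve $B_0\subset E\times E$ over $\FF_p$ of class $m(e_1f_1+e_2f_2)$ for some $m>0$. It is a hypersurface section for the embedding defined by $\OO(3\cdot0)\boxtimes\OO(3\cdot0)$. Lifting its equation, we obtain a smooth curve $B\subset\cE\times\cE$ over $\ZZ_p$. We set
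\[
 Y:=B\times\cE\,\subset\,\cE^3\qquad\text{and}\qquad\X:=\cA\times_{\cE^3}Y,
\]
and we let $\rho:\X\to Y$ be the projection. Then $\X$ is a formal variety of dimension three with special fibre $X_0=B_0\times E\times E$.

We use the symbols $e_i,f_i$ also for their restrictions to $X_0$ and $Y_0$. Consider the algebraic classes
\[
 \gamma:=D_{13}=e_1f_3+e_3f_1\qquad\text{and}\qquad z:=\gamma\,e_4f_4.
\]

\begin{Theorem}\label{thm: threefold}
The class $z$ lies in $\Hdg^2(\X)$ and satisfies $z\gamma=-2m$. On the other hand, $\ch_2(\cF)\,\gamma=0$ for every coherent sheaf $\cF$ on $\X_W$. In particular, $z$ is non-algebraisable.
\end{Theorem}

The proof uses that the fibres of $\rho$ on which a sheaf has non-zero cohomology form an effective divisor. This observation is familiar from the study of vector bundles on non-algebraic elliptic surfaces, see, for example, \cite{BH}.

\begin{proof}
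\emph{Step 1: the class $z$.} On $E\times E$, the products of $e_1e_2$ and of $f_1e_2$ with the class of $B_0$ are zero. So these two classes vanish on $B_0$, and hence $\gamma e_2=0$ on $X_0$. It follows that
\[
 z\,=\,\gamma\,e_4\,(f_4+te_2).
\]
Both $\gamma$ and $f_4+te_2$ lie in $\Fil^1$, so $z\in\Fil^2$. Moreover, $\gamma^2=-2e_1f_1e_3f_3$, and $e_1f_1$ has degree $m$ on $B_0$. This gives $z\gamma=-2m$.

\emph{Step 2: two numerical constraints.} From now on, we work over $W$. Let $\cF$ be a coherent sheaf on $\X$. By Proposition \ref{prop: necessary}, we have
\[
 \ch_2(\cF)\,f_2\,(f_4+te_2)\,\in\,\Fil^4H^6(X_0)\,=\,0.
\]
The summand $\ch_2(\cF)f_2f_4$ is zero, because it has slope $4$ and $H^6(X_0)$ has slope $3$. As $t\neq0$, we obtain
\begin{equation}\label{eq: first}
 \ch_2(\cF)\,e_2f_2\,=\,0.
\end{equation}
Apply this also to the twist of $\cF$ by the line bundle $\OO(0)$ pulled back from the third factor. This yields $\ch_1(\cF)\,e_2f_2e_3f_3=0$. The class $e_2f_2e_3f_3$ is $m$ times the class of a fibre of $\rho$, so
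\begin{equation}\label{eq: second}
 \ch_1(\cF)\text{ has degree zero on the fibres of }\rho.
\end{equation}

The relative tangent bundle of $X_0\to Y_0$ is trivial. By Grothendieck--Riemann--Roch and \eqref{eq: second}, the complex $R\rho_*\cF$ has rank zero, and
\[
 \delta(\cF)\,:=\,\rho_*\ch_2(\cF)\,=\,\ch_1(\rho_*\cF)-\ch_1(R^1\rho_*\cF)\,\in\,A^1(Y_0).
\]
The function $\delta$ is additive, and we have to show that $\delta(\cF)\gamma=0$.

The class $e_2f_2$ on $Y_0$ is $m$ times the class of a fibre of $Y_0\to B_0$. An effective divisor that has intersection number zero with it is a sum of such fibres, and $\gamma$ has degree zero on these fibres. In view of \eqref{eq: first}, we conclude:
\begin{equation}\label{eq: effective}
 \text{if $\delta(\cF)$ is a multiple of an effective class, then }\delta(\cF)\gamma=0.
\end{equation}

We will combine this with the following remark. If $\cM$ is a coherent sheaf of rank zero on the regular scheme $Y$, then
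\begin{equation}\label{eq: determinant}
 \ch_1(\cM)\,=\,\sum_{\Gamma\neq Y_0}{\rm length}_\Gamma(\cM)\cdot[\Gamma\cap Y_0],
\end{equation}
where $\Gamma$ runs through the prime divisors of $Y$. To see this, restrict $\det\cM$ to $Y_0$ and note that $\OO(Y_0)$ is trivial.

\emph{Step 3: sheaves of rank zero.} Let $\cF$ have rank zero. We may assume that it is flat over $W$. Then $\ch_1(\cF)$ is the effective divisor associated to $\cF_0$. By \eqref{eq: second}, the support of $\cF_0$ does not dominate $Y_0$. Hence the coherent sheaf $\rho_*\sHom(\cF,\cF)$ on $Y$ has rank zero. Its annihilator is a non-zero ideal of $\OO_Y$, which kills the identity of $\cF$ and thus kills $\cF$.

This ideal contains a product of ideals of integral closed subschemes $\Gamma\subsetneq Y$. So $\cF$ has a finite filtration, each of whose quotients $\cG$ is killed by the ideal of one such $\Gamma$. Then $\rho_*\cG$ and $R^1\rho_*\cG$ are $\OO_\Gamma$-modules. By \eqref{eq: determinant}, the class $\delta(\cG)$ is zero or a multiple of $[\Gamma\cap Y_0]$. Now \eqref{eq: effective} gives $\delta(\cG)\gamma=0$, and therefore $\delta(\cF)\gamma=0$.

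\emph{Step 4: sheaves of positive rank.} We argue by induction on the rank. By Step 3, we may divide $\cF$ by its largest subsheaf of rank zero, and so we assume that $\cF$ is torsion free.

Suppose first that $\rho_*\cF=0$. Then $R^1\rho_*\cF$ has rank zero. By \eqref{eq: determinant}, the class $-\delta(\cF)$ is effective, and \eqref{eq: effective} applies.

Otherwise, since $Y$ is projective, there exist a line bundle $\cM$ on $Y$ and a non-zero map $\cM\to\rho_*\cF$. The adjoint map $\rho^*\cM\to\cF$ is injective, because $\cF$ is torsion free. Its cokernel has smaller rank than $\cF$, and $\delta(\rho^*\cM)=0$ by the projection formula. This completes the induction.
\end{proof}

\subsection{All dimensions and codimensions}

\begin{Corollary}\label{cor: all}
Let $p$ be a prime and let $2\leq r\leq d-1$. Then there exists a formal variety of dimension $d$ over $\ZZ_p$ with a non-algebraisable class in $\Hdg^r$. If $r\leq d-2$, then it can be chosen to be a formal abelian scheme.
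\end{Corollary}

\begin{proof}
Apply Lemma \ref{lem: products} with $a=r-2$. For the first assertion, use the threefold of Theorem \ref{thm: threefold} and $b=d-1-r$. For the second, use the fourfold of Theorem \ref{thm: weil} and $b=d-2-r$.
\end{proof}

\begin{Remark}
By Proposition \ref{prop: simple}, neither range can be enlarged. By Theorem \ref{thm: ammn}, the class in each of these examples is the Chern character of an element of $\widehat K_0(\X)$. It is thus the algebraisation step in \eqref{starstar} that fails, and it fails modulo numerical equivalence.
\end{Remark}

\end{document}
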